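\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\Ind}{\mathsf{L}}
\newcommand{\Cp}{\mathsf{C}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Complete photonic band gaps for networks of thin dielectric tubes
and an application to disordered media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Maxwell's equations in a nonmagnetic medium formed by a
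three-dimensional network of thin dielectric tubes. We prove that every
uniformly connected network with bounded holes, periodic or not, has a
complete band gap when the tubes are thin and their permittivity
$\Lambda$ is large. The proof rests on the different polarizability of a
tube along and across its center curve. As an application we construct a
statistically isotropic, mixing random medium that is not hyperuniform
and has a complete band gap in infinite volume. We also construct
periodic media with a complete gap $(\omega_-,\omega_+)$ such that
$\omega_+/\omega_-\geq c\Lambda^{5/18}(\log\Lambda)^{-1/2}$. Complete
gaps can therefore be arbitrarily wide, and at high contrast they can be
wider than the gap of the one-dimensional quarter-wave stack.
\end{abstract}

{\small\noindent
Mathematics subject classifications (MSC2020): 35Q61, (35P05, 78A48)\\
Short title: Band gaps for networks of thin tubes}

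\section{Introduction}
This paper concerns time-harmonic electromagnetic waves in a
three-dimensional medium made of two lossless, isotropic, nonmagnetic
materials with relative permittivities $1$ and $\Lambda>1$. The second
material fills a thin neighborhood of a network of curves. We look for
\emph{complete band gaps}, i.e., frequency intervals
$(\omega_-,\omega_+)$ in which no wave of any direction or polarization
propagates. Our aim is to decide whether such gaps require long-range
order, and whether their width is limited by that of one-dimensional
gaps.

Photonic band gaps were proposed in \cite{Joh,Yab} and found numerically
for the diamond structure in \cite{HCS}. Existence proofs at high
contrast are available for two-dimensional and scalar periodic models
(see, e.g., \cite{FigKuc,HemLie}). The closest rigorous result known to
us is due to Filonov \cite{Fil}, who designed periodic piecewise constant
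coefficients for which the three-dimensional Maxwell operator has gaps.

Gaps also appear in simulations of finite amorphous networks
\cite{EKN,FTS}. In \cite{FTS} they were attributed in part to
\emph{hyperuniformity}, the suppression of density fluctuations at large
scales. Klatt, Steinhardt and Torquato \cite{KST22} asked whether the
gaps of disordered networks survive in infinite volume. In their planar
computations the gaps closed, except for sufficiently stealthy
hyperuniform ensembles, whose structure factor vanishes near the origin.
We know of no proof of a complete gap for a statistically isotropic,
mixing medium in three dimensions.

A second open problem is how wide a gap can be at a given contrast
\cite{Men,RecTor}. In one dimension the first gap is maximized by the
quarter-wave stack \cite{Ost}, for which
\begin{equation}\label{eq:qws}
  \frac{\omega_+-\omega_-}{\omega_++\omega_-}
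  =\frac2\pi\arcsin\frac{\sqrt\Lambda-1}{\sqrt\Lambda+1},
  \qquad\text{so that}\qquad
  \frac{\omega_+}{\omega_-}\sim\frac\pi2\Lambda^{1/4}
  \quad\text{as }\Lambda\to\infty .
\end{equation}
Numerically optimized three-dimensional structures have much narrower
gaps, and their growth with the contrast was found in \cite{KST21} to
follow that of the stack.

Our main result is that every network satisfying three simple geometric
conditions has a complete gap, provided that the tubes are thin and the
contrast is high. It follows that complete gaps do exist in infinite
isotropic disordered media, and that hyperuniformity is not necessary for
them. We then show that \eqref{eq:qws} is not an upper bound in three
dimensions, even in order of magnitude: up to a logarithm we reach the
exponent $5/18>1/4$. These results require very large $\Lambda$. They say
nothing about planar structures or about the contrast of a particular
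optical material, and we do not determine the optimal exponent.

The idea comes from the work of Capdeboscq, Griesmaier and Kn\"oller
\cite{CGK}, which extends \cite{BCGF}. They showed that the polarization
tensor of a thin curved tube has the eigenvalue $1$ along the center
curve, and agrees across it with the planar tensor of the cross-section.
For a disk of radius $\rho$ the latter is $2/(\Lambda+1)$ times the
identity. The induced dipole density is thus of order $\Lambda\rho^2$
along the curve, but only of order $\rho^2$ across it. That theorem
concerns one tube and fixed $\Lambda$. We prove a variational counterpart
for networks that is uniform in $\Lambda$. The tangential field is tested
with a current along the center curve. The transversal field is removed
by correctors that are chosen on cross-sections and glued along the
curve. The network then acts as a circuit of capacitors and inductors, a
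picture that is familiar in the physics of metallic structures
\cite{Pen,Sie}.

We proceed as follows. Section~\ref{sec:setting} describes the model, and
Section~\ref{sec:criterion} gives a criterion for gaps that does not use
periodicity. The main theorem is stated and proved in
Section~\ref{sec:main}. We apply it to disordered media in
Section~\ref{sec:random}, and we construct wide gaps in
Section~\ref{sec:wide}. The appendix contains auxiliary results.

\section{Wave propagation in networks of thin tubes}\label{sec:setting}
Let $D\subseteq\R^3$ be measurable, and let $\eps=\Lambda$ in $D$ and
$\eps=1$ elsewhere. In units where the speed of light is one, the
electric field at frequency $\omega$ satisfies
$\curl\curl E=\omega^2\eps E$. The \emph{Maxwell operator} $\Mcal$ is the
nonnegative self-adjoint operator in $L^2(\R^3,\eps\,dx)^3$ defined by
the form $\|\curl E\|^2$ on $H(\curl;\R^3)$. Here $\|\cdot\|$ is the
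unweighted norm of $L^2$ or $\ell^2$, and $\|\cdot\|_\eps$ will denote
the weighted norm. An interval $(\omega_-,\omega_+)\subset(0,\infty)$ is
a \emph{complete band gap} if $\omega^2$ lies outside the spectrum of
$\Mcal$ for all $\omega$ in this interval. It suffices to consider real
fields.

The kernel of $\Mcal$ consists of the square integrable gradients, and we
put
\begin{equation*}
  [E]:=\min_{\nabla\phi\in L^2}\|E-\nabla\phi\|_\eps .
\end{equation*}
Every $E\in H(\curl;\R^3)$ differs by such a gradient from a divergence
free field $A\in H^1(\R^3)^3$, and $\|\nabla A\|=\|\curl E\|$. We write
$A_r(x)$ for the mean of a field $A$ over the ball $B(x,r)$.

Let $K\subset\R^3$ be a locally finite union of simple rectifiable arcs,
the \emph{edges}, that meet only in their end points, the
\emph{vertices}. Given $L\geq1$, we call $K$ an \emph{$L$-network} if
\begin{itemize}
\item[(N1)] every edge has length between $1$ and $L$;
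\item[(N2)] any $x,y\in K$ are joined by a path in $K$ of length at most
  $L|x-y|$;
\item[(N3)] $\dist(x,K)\leq L$ for all $x\in\R^3$.
\end{itemize}
A \emph{thin tubular network} of radius $\rho$ is a measurable set $D$
with
\begin{equation}\label{eq:D}
  \{\dist(\cdot,K)<\rho\}\subseteq D\subseteq\{\dist(\cdot,K)<L\rho\}.
\end{equation}
The cross-sections may thus vary and twist, and the junctions may have
any shape compatible with \eqref{eq:D}. After scaling, every connected,
triply periodic network of straight edges satisfies (N1)--(N3) for some
$L$.

\begin{remark}\label{rem:holes}
Dilating a divergence free field shows that the positive spectrum of
$\Mcal$ accumulates at zero. Since $\Mcal$ is unbounded, a complete band
gap has positive spectrum on both sides. Condition (N3) cannot be
dropped. If $\R^3\setminus D$ contains arbitrarily large balls, then
truncated plane waves form Weyl sequences at every frequency, and there
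is no gap.\hfill$\lozenge$
\end{remark}

\section{The band gap criterion}\label{sec:criterion}
Consider a graph of bounded degree with oriented edges $e$. Let $\Zcal$
be the closed subspace of those $v=(v_e)_e\in\ell^2$ for which inflow
equals outflow at every vertex. Suppose that compactly supported fields
$j_e$ and $F_e$ are attached to each edge, with locally finite supports,
and write $j_v=\sum_e v_ej_e$ and $F_v=\sum_e v_eF_e$. The constants
$\Cp$ and $\Ind$ below play the roles of a capacitance and an inductance.

\begin{proposition}\label{pro:criterion}
Assume that $\int j_e\cdot F_{e'}\,dx=\delta_{ee'}$ and that $j_v$ is
divergence free for $v\in\Zcal$. Let $\Cp,\Ind,T>0$ be such that
\begin{itemize}
\item[(a)] $\int\eps^{-1}|j_v|^2\,dx\leq\Cp^{-1}\|v\|^2$ for all
  $v\in\ell^2$;
\item[(b)] $F_v\in H(\curl;\R^3)$ and
  $\|\curl F_v\|^2\leq\Ind^{-1}\|v\|^2$ for all $v\in\ell^2$;
\item[(c)] $[A]\leq T\|\nabla A\|$ for every $A\in H^1(\R^3)^3$ with
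  $\int A\cdot j_v\,dx=0$ for all $v\in\Zcal$.
\end{itemize}
Then $\Mcal$ has no spectrum $\lambda$ with
$(\Ind\Cp)^{-1}<\lambda<T^{-2}$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $(\ker\Mcal)^\perp$ in the
weighted space. It preserves the curl, and $\|\Pi F\|_\eps=[F]$. Let
$E=\Pi E$ belong to the domain of $\Mcal$. By (a) there is $v\in\Zcal$
with $\int E\cdot j_w\,dx=\langle v,w\rangle$ for all $w\in\Zcal$. We set
$E_-:=\Pi F_v$ and $E_+:=E-E_-$.

Divergence free fields in $L^2$ annihilate gradients. Hence
\begin{equation*}
  \|v\|^2=\int E_-\cdot j_v\,dx\leq\Cp^{-1/2}\|v\|\,\|E_-\|_\eps ,
\end{equation*}
and (b) gives $\|\curl E_-\|^2\leq(\Ind\Cp)^{-1}\|E_-\|_\eps^2$. Moreover
$\int E_+\cdot j_w\,dx=0$ for all $w\in\Zcal$. Applying (c) to the
divergence free part of $E_+$ gives
$\|\curl E_+\|^2\geq T^{-2}\|E_+\|_\eps^2$.

We conclude with the usual sign flip for indefinite forms. Let
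$q(F):=\|\curl F\|^2-\lambda\|F\|_\eps^2$ and
$\delta:=\min\{\lambda-(\Ind\Cp)^{-1},T^{-2}-\lambda\}$. Then
\begin{equation*}
  \langle(\Mcal-\lambda)E,E_+-E_-\rangle_\eps=q(E_+)-q(E_-)
  \geq\frac\delta2\bigl(\|E\|_\eps^2+\|E_+-E_-\|_\eps^2\bigr).
\end{equation*}
Thus $\|(\Mcal-\lambda)E\|_\eps\geq\delta\|E\|_\eps$. As $\Mcal$ is
self-adjoint and $\lambda\neq0$, the claim follows.
\end{proof}

\section{The band gap of a thin tubular network}\label{sec:main}
In this section all constants depend only on $L$.

\begin{theorem}\label{thm:main}
For every $L\geq1$ there are $C,\rho_0>0$ with the following property.
If $K$ is an $L$-network, $0<\rho<\rho_0$, and $D$ satisfies
\eqref{eq:D}, then $\Mcal$ has no spectrum $\omega^2$ with
\begin{equation}\label{eq:gap}
  \frac{C}{\Lambda\rho^2|\log\rho|}<\omega^2<
  \frac{1}{C(\Lambda\rho^2+|\log\rho|)} .
\end{equation}
In particular, if $\min\{|\log\rho|,\Lambda\rho^2\}>2C^2$, there is a
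complete band gap with
$(\omega_+/\omega_-)^2\geq\min\{|\log\rho|,\Lambda\rho^2\}/(2C^2)$.
\end{theorem}

The main step is the next proposition. It says that only the tangential
component of a field can polarize the tubes strongly. If that component
has no circulation, then one potential cancels almost the whole field in
the tubes, at a moderate cost outside.

\begin{proposition}\label{pro:corrector}
Let $K$ be an $L$-network, let $\rho<1/2$, and let $D$ satisfy
\eqref{eq:D}. Suppose that $A\in H^1(\R^3)^3$ and that
$\oint A_\rho\cdot dx=0$ along every cycle of $K$. Then there is a smooth
function $\phi$ with
\begin{equation*}
  \int_D|A-\nabla\phi|^2\,dx\leq C\rho^2\|\nabla A\|^2,\qquad
  \int_{\R^3}|A-\nabla\phi|^2\,dx\leq C|\log\rho|\,\|\nabla A\|^2 .
\end{equation*}
\end{proposition}

\begin{proof}
By assumption there is $u:K\to\R$ whose increments along paths in $K$ are
the line integrals of $A_\rho$. We extend $u$ by Whitney's method
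\cite[Ch.~VI]{Ste}.

The function $r(x):=\max\{\rho,\dist(x,K)\}$ is $1$-Lipschitz with values
in $[\rho,L]$. Vitali's lemma gives points $x_i$, with $r_i:=r(x_i)$,
such that the balls $B(x_i,r_i/20)$ are disjoint and the balls
$B(x_i,r_i/4)$ cover $\R^3$. Let $B_i:=B(x_i,r_i/2)$. If $B_k$ meets
$B_i$, then $1/3\leq r_k/r_i\leq3$, and for each $i$ there are at most
$C$ such $k$. We choose a smooth partition of unity $(\varphi_i)_i$
subordinate to $(B_i)_i$ with $|\nabla\varphi_i|\leq C/r_i$. Let
$z_i\in K$ be a nearest point to $x_i$, let $a_i$ be the mean of $A$ over
$B_i$, and define
\begin{equation*}
  \phi_i(x):=u(z_i)+a_i\cdot(x-z_i),\qquad
  \phi:=\sum_i\varphi_i\phi_i .
\end{equation*}
Inside a tube the term $u(z_i)$ integrates the tangential field, while
the linear term is the corrector on the cross-section. In $B_i$ we have
\begin{equation}\label{eq:gradphi}
  \nabla\phi-A=\sum_k\varphi_k(a_k-A)+\sum_k(\phi_k-\phi_i)\nabla\varphi_k .
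\end{equation}

Suppose that $B_k$ meets $B_i$, and let $\gamma$ be a shortest path in
$K$ from $z_i$ to $z_k$, parametrized by arc length. Then
\begin{equation*}
  \phi_k(x)-\phi_i(x)
  =\int_\gamma(A_\rho-a_i)\cdot dy+(a_k-a_i)\cdot(x-z_k).
\end{equation*}
By (N2) the length of $\gamma$ is at most $6Lr_i$, and
$|\gamma(s)-\gamma(s')|\geq|s-s'|/L$. Therefore
\begin{equation*}
  \iint\frac{ds\,ds'}{|\gamma(s)-\gamma(s')|+\rho}
  \leq Cr_i\log\frac{2r_i}{\rho}.
\end{equation*}
The ball $B_i^*:=B(x_i,8Lr_i)$ contains $B_k$ and the
$\rho$-neighborhood of $\gamma$. With
$g_i:=\|\nabla A\|_{L^2(B_i^*)}$, Lemma~\ref{lmm:trace} yields
$|a_k-a_i|^2\leq Cg_i^2/r_i$ and
$|\phi_k-\phi_i|^2\leq Cr_i\log(2r_i/\rho)g_i^2$ in $B_i$. Inserting this
into \eqref{eq:gradphi} and using Poincar\'e's inequality we get
\begin{equation*}
  \int_{B_i}|A-\nabla\phi|^2\,dx\leq Cr_i^2\log\frac{2r_i}{\rho}\,g_i^2 .
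\end{equation*}

For each $m\geq0$ the balls $B_i^*$ with $2^m\rho\leq r_i<2^{m+1}\rho$
have bounded overlap. These indices therefore contribute at most
$C(m+1)4^m\rho^2\|\nabla A\|^2$. Summing over $2^m\rho\leq L$ gives the
second estimate. If $B_i$ meets $D$, then $r_i\leq2L\rho$, which gives
the first.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We verify the hypotheses of Proposition~\ref{pro:criterion}. A simple
path between two points of an edge either stays on that edge or contains
another edge. So, by (N1) and (N2), two points at arc distance $s$ on an
edge are at least $s/L^2$ apart. The midpoint $m_e$ of an edge $e$ has
distance at least $1/(2L)$ from all other edges, and at least $1/L$ from
their midpoints. In particular, a unit ball meets at most $C$ edges.

We define the tangential current $j_e$ by
\begin{equation*}
  \int j_e\cdot A\,dx=\int_eA_\rho\cdot dx
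  \qquad\text{for all }A\in L^2(\R^3)^3 .
\end{equation*}
It vanishes outside the $\rho$-neighborhood of $e$, which lies in $D$.
Testing with gradients shows that $j_v$ is divergence free for
$v\in\Zcal$. Since $|j_e|\leq C\rho^{-2}$ and $\|j_e\|_{L^1}\leq L$, and
since the supports have bounded overlap, (a) holds with
$\Cp=\Lambda\rho^2/C$.

Let $r_0:=1/(4L)$, $r_1:=r_0/(4L^2)$ and $\rho_0:=r_1^2$. Removing from
$e$ the subarc of length $r_0$ centered at $m_e$ leaves two arcs that are
at least $4r_1$ apart. Choose $\psi_e$ with $|\nabla\psi_e|\leq C$ that
equals $0$ in the $r_1$-neighborhood of the initial arc and $1$ in that
of the final arc. Let $h=1$ on $[0,\rho]$,
$h(t)=\log(r_1/t)/\log(r_1/\rho)$ on $[\rho,r_1]$, and $h=0$ beyond
$r_1$. We set
\begin{equation*}
  F_e:=h_e\nabla\psi_e,\qquad h_e:=h(\dist(\cdot,e)).
\end{equation*}
These fields are uniformly bounded and supported in the disjoint balls
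$B(m_e,r_0)$. Hence $\int j_{e'}\cdot F_e\,dx=0$ for $e'\neq e$, while
$\int j_e\cdot F_e\,dx=\int j_e\cdot\nabla\psi_e\,dx=1$. For $t\leq1$ the
$t$-neighborhood of $e$ has volume at most $Ct^2$. Summing over dyadic
values of $t$ we find
\begin{equation*}
  \|\curl F_e\|^2=\|\nabla h_e\times\nabla\psi_e\|^2\leq C/|\log\rho| .
\end{equation*}
Thus (b) holds with $\Ind=|\log\rho|/C$.

Finally, each cycle of $K$ defines an element of $\Zcal$.
Proposition~\ref{pro:corrector} therefore gives (c) with
$T^2=C(\Lambda\rho^2+|\log\rho|)$, and \eqref{eq:gap} follows.
\end{proof}

\begin{remark}
The results of Figotin and Klein \cite{FigKle} on Anderson localization
of light assume that a periodic nonmagnetic background has a gap.
Theorem~\ref{thm:main} verifies this assumption at high contrast for,
e.g., the cubic and diamond networks of thin rods.\hfill$\lozenge$
\end{remark}

\section{Band gaps in disordered media}\label{sec:random}
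A stationary random set $D$ is \emph{hyperuniform} if the variance of the
volume of $D\cap B(0,t)$ is $o(t^3)$ as $t\to\infty$. For a point process
one counts points instead.

\begin{theorem}\label{thm:random}
There is $c>0$ such that for every sufficiently large $\Lambda$ there
exists a random thin tubular network $D$ with the following properties.
\begin{itemize}
\item[(a)] Its law is invariant under all isometries of $\R^3$ and mixing
  under translations.
\item[(b)] Neither $D$ nor its set of vertices is hyperuniform.
\item[(c)] A deterministic interval with
  $\omega_+/\omega_-\geq c\sqrt{\log\Lambda}$ is almost surely a complete
  band gap.
\end{itemize}
\end{theorem}

We first show that every point pattern with a hard core and bounded holes
carries an admissible network. The rule is a variant of the relative
neighborhood graph \cite{Tou}.

\begin{lemma}\label{lmm:delone}
Suppose that distinct points of $X\subset\R^3$ are at least $1$ apart,
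and that $X$ meets every closed ball of radius $R$. Join distinct
$x,y\in X$ by a segment whenever
\begin{equation*}
  \max\{|z-x|^2,|z-y|^2\}>|x-y|^2-\tfrac12
  \qquad\text{for all }z\in X\setminus\{x,y\}.
\end{equation*}
The union $K$ of these segments is an $L$-network with vertex set $X$,
where $L$ depends only on $R$.
\end{lemma}

\begin{proof}
For an edge $[x,y]$ and $z\in X\setminus\{x,y\}$ we have
\begin{equation}\label{eq:power}
  2(z-x)\cdot(z-y)=|z-x|^2+|z-y|^2-|x-y|^2>\tfrac12 .
\end{equation}
The ball with diameter $[x,y]$ thus contains no further point of $X$, so
$|x-y|\leq2R$.

A pair that is not joined can be replaced by two pairs whose squared
distances are smaller by at least $1/2$. By induction, points of $X$ at
distance at most $2R+1$ are connected by a bounded number of edges.
Chaining such pairs along a straight line, we see that any $p,q\in K$ are
joined by a path of length at most $C(1+|p-q|)$.

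It remains to consider points $p\in[x,y]$ and $q\in[z,w]$ on different
edges with $|p-q|\leq1$. The function
$\ell(\xi):=(\xi-x)\cdot(\xi-y)-(\xi-z)\cdot(\xi-w)$ is affine, and
$|\nabla\ell|\leq C$. If the edges have no common end point, then
\eqref{eq:power} gives $\ell(q)-\ell(p)\geq1/2$, so $|p-q|\geq1/C$. If
$x=z$, then $\ell(x)=0$, $\ell(y)<-1/4$ and $\ell(w)>1/4$, so
$|p-x|+|q-x|\leq C|p-q|$. Hence edges meet only in end points, and (N2)
holds. Conditions (N1) and (N3) are clear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
We use random sequential adsorption \cite{Pnr}. Points arrive according
to a Poisson process of unit intensity in $\R^3\times(0,\infty)$, and a
point is accepted unless an earlier accepted point is at distance less
than $3$. This is well defined. Indeed, consider chains of $k$ arrivals
with decreasing times below $t$ and steps shorter than $3$ that start in
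a given unit ball. Their expected number is at most $(Ct)^k/k!$, so
almost surely each decision depends on finitely many arrivals. The
arrival positions are dense, and hence the set $X_0$ of accepted points
meets every closed ball of radius $3$.

We mark each arrival independently with two fair coins and a uniformly
distributed unit vector $\theta$. Let $X$ consist of $X_0$ and of the
points $x+\theta$ for those $x\in X_0$ whose first coin shows heads.
Lemma~\ref{lmm:delone} with $R=3$ gives an $L$-network $K$. Let
$\rho:=\Lambda^{-1/4}$. We define $D$ as the $\rho$-neighborhood of $K$,
together with the balls $B(x,L\rho)$ for those $x\in X_0$ whose second
coin shows heads. For large $\Lambda$ these balls are disjoint, and the
tubes fill a volume of at most $C_0L\rho^3$ in each, with an absolute
constant $C_0$. After enlarging $L$, each ball adds a volume of at least
$\rho^3$.

The set $D$ is an isometry equivariant function of a marked Poisson
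process, which gives (a). The ball $B(0,t-1)$ contains at least $ct^3$
points of $X_0$ for large $t$. Conditioning on everything except the
first coins shows that the number of vertices in $B(0,t)$ has variance at
least $ct^3/4$. Conditioning on everything except the second coins shows
that the volume of $D\cap B(0,t)$ has variance at least $c\rho^6t^3/4$.
This is (b), and (c) follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Wide band gaps from coiled cables}\label{sec:wide}
The gap in Theorem~\ref{thm:main} grows slowly because the inductance of
an edge is only logarithmic. We now wind each edge into a coil. To
suppress eddy currents in the wire, we split it into many strands that
keep changing places, as in the Litz wires of electrical engineering.

\begin{theorem}\label{thm:wide}
There is $c>0$ such that for every sufficiently large $\Lambda$ some
periodic union $D$ of rods has a complete band gap with
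\begin{equation*}
  \frac{\omega_+}{\omega_-}\geq c\,\frac{\Lambda^{5/18}}{\sqrt{\log\Lambda}} .
\end{equation*}
\end{theorem}

In this section all constants are absolute. For a large integer $n$ we
set
\begin{equation*}
  N:=20n,\qquad p:=\lceil n^{3/2}\rceil,\qquad M:=p^2,\qquad
  b:=1600p,\qquad\rho:=1/4 .
\end{equation*}
Thus $M$, $b^2$ and $n^3$ are comparable. A \emph{coordinate plane} is a
plane on which one coordinate is constant.

\subsection{The construction}
We begin with a coarse graph in $\Z^3$. The points of $N\Z^3$ are its
\emph{nodes}, and neighboring nodes are joined by lattice paths called
\emph{links}. The link from $0$ to $(0,0,N)$ first rises along the axis
to height $9n$. Then it repeats the following $n$ times: it runs through
the horizontal square spiral
$(0,0),(1,0),(1,1),(0,1),(-1,1),\dots,(n,-n)$, rises by one, returns to
the axis via $(0,-n)$, and rises by one. Finally it follows the axis from
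height $11n$ to height $N$. This link has length between $n^3$ and
$Cn^3$, contains every lattice point of the axis between its nodes, and
satisfies
\begin{equation}\label{eq:area}
  \int(x_1\,dx_2-x_2\,dx_1)\geq n\Bigl(\sum_{k=1}^nk(8k-1)-n^2\Bigr)\geq n^4 .
\end{equation}
Its \emph{column} is $[-3n,3n]^2\times[5n,15n]$. All other links and
columns arise by cyclic permutation of the coordinates and translation by
$N\Z^3$. The columns are disjoint, and each meets only its own link. We
call the lattice points on links \emph{sites} and their unit edges
\emph{steps}.

Next we magnify this graph by the factor $b$ and replace it by $M$
disjoint copies. To each site $z$ we assign the box
$S_z:=bz+\{0,\dots,b/4-1\}^3$. The following lemma, in the spirit of
Kolmogorov and Barzdin \cite{KolBar}, is proved in
Appendix~\ref{app:routing}.

\begin{lemma}\label{lmm:routing}
For each step from $z$ to $z'$ one can choose, periodically, $M$ parallel
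lattice segments, called bridges, that join the facing sides of $S_z$ and
$S_{z'}$ and have the following property. However the bridges of each
step are labeled by $1,\dots,M$, every box $S_z$ contains vertex disjoint
lattice trees $T_{z,1},\dots,T_{z,M}$ such that $T_{z,i}$ contains the
ends in $S_z$ of all bridges labeled $i$. Each tree lies in a union of at
most $C$ axis parallel segments.
\end{lemma}

We mark a point $x_{z,i}$ in each tree. The trees and marked points in a
box are chosen periodically, and so that they depend only on which bridge
ends share a label, not on the names of the labels. A periodic labeling
will be fixed in Lemma~\ref{lmm:mixing}. Let $\Ncal$ be the union of all
trees and bridges, and let $D$ be its $\rho$-neighborhood. For a step $s$
from $z$ to $z'$, let $\gamma_{s,i}$ be the simple path from $x_{z,i}$ to
$x_{z',i}$ through $T_{z,i}$, the bridge labeled $i$, and $T_{z',i}$. Its
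length is at most $Cb$.

\subsection{The choice of the labeling}
For $A\in H^1(\R^3)^3$ and $z\in\Z^3$ we write $a_z:=A_b(bz)$ and
$g_z:=\|\nabla A\|_{L^2(B(bz,5b))}$. The voltage of the $i$th strand
along a step $s$ from $z$ to $z'$, and its mean over the strands, are
\begin{equation*}
  V_i(s):=\int_{\gamma_{s,i}}A_\rho\cdot dx
  +a_z\cdot(x_{z,i}-bz)-a_{z'}\cdot(x_{z',i}-bz'),\qquad
  V(s):=\frac1M\sum_{i=1}^MV_i(s).
\end{equation*}
The next lemma says that the strands can be arranged so that they all
pick up nearly the same voltage.

\begin{lemma}\label{lmm:mixing}
There is a periodic labeling such that for all $A\in H^1(\R^3)^3$, every
step $s$ from $z$ to $z'$, and every set $\sigma$ of steps of one link
$e$,
\begin{align}
  |V(s)-ba_z\cdot(z'-z)|&\leq Cb^{1/2}g_z,\label{eq:mean}\\
  \sum_{i=1}^M\Bigl|\sum_{s\in\sigma}\bigl(V_i(s)-V(s)\bigr)\Bigr|^2
  &\leq Cb^3\log n\sum_{z\in e}g_z^2 .\label{eq:fluct}
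\end{align}
\end{lemma}

\begin{proof}
Consider the Hilbert space $H^1(B(bz,5b))^3$ modulo constants, with norm
$g_z$. We define a linear map $R_s$ from this space to $\R^M$ by
\begin{equation*}
  (R_sA)_i:=V_i(s)-ba_z\cdot(z'-z)
  =\int_{\gamma_{s,i}}(A_\rho-a_z)\cdot dx
  +(a_z-a_{z'})\cdot(x_{z',i}-bz').
\end{equation*}
Lemma~\ref{lmm:trace} gives $|a_z-a_{z'}|^2\leq Cg_z^2/b$. Since
$\gamma_{s,i}$ lies in at most $C$ segments, it also gives
$|(R_sA)_i|^2\leq Cb\log n\,g_z^2$. Thus
$\tr(R_sR_s^*)\leq CMb\log n$. The paths $\gamma_{s,i}$ are disjoint
lattice paths, so the inequalities of Cauchy--Schwarz, Jensen and
Poincar\'e show that
\begin{equation*}
  |R_sA|^2\leq Cb\|A-a_z\|^2_{L^2(B(bz,5b))}+CMbg_z^2\leq Cb^3g_z^2 .
\end{equation*}
This proves \eqref{eq:mean} for every labeling.

Now choose independent, uniformly distributed labelings for the steps of
the three links that start at the origin, and extend them periodically.
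Let $P$ be the orthogonal projection onto the vectors of mean zero in
$\R^M$, and let $Y_s:=PR_sR_s^*P$. Then $0\leq Y_s\leq Cb^3$. Renaming
the labels on all steps by one permutation preserves the distribution and
conjugates $Y_s$ by that permutation. Hence the expectation
$\mathbb{E}Y_s$ is a multiple of $P$, and the trace bound gives
$\|\mathbb{E}Y_s\|\leq Cb\log n$.

The matrix $Y_s$ depends only on the labelings of steps that share a site
with $s$. Apart from the first and the last one, the steps of a link
therefore split into three classes within which the $Y_s$ are
independent. For independent symmetric $M\times M$ matrices with
$0\leq Y_s\leq\beta$, the matrix Chernoff inequality
\cite[Thm.~5.1.1]{Tro} states that
\begin{equation*}
  \mathbb{E}\Bigl\|\sum Y_s\Bigr\|
  \leq2\Bigl\|\sum\mathbb{E}Y_s\Bigr\|+\beta\log M .
\end{equation*}
We obtain
$\mathbb{E}\|\sum_{s\in e}Y_s\|\leq C(n^3b+b^3)\log n\leq Cb^3\log n$.
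Some labeling satisfies this bound for all three links, with a larger
$C$. The operator $(A^s)_{s\in e}\mapsto\sum_{s\in e}PR_sA^s$ has squared
norm $\|\sum_{s\in e}Y_s\|$. Taking $A^s=A$ for $s\in\sigma$ and $A^s=0$
otherwise yields \eqref{eq:fluct}.
\end{proof}

\subsection{The band gap}
\begin{proof}[Proof of Theorem~\ref{thm:wide}]
We apply Proposition~\ref{pro:criterion} to the graph of nodes and links,
with the currents defined by
\begin{equation}\label{eq:cable}
  \int j_e\cdot A\,dx
  =\frac1M\sum_{i=1}^M\sum_{s\in e}\int_{\gamma_{s,i}}A_\rho\cdot dx .
\end{equation}
As before, $j_v$ is divergence free for $v\in\Zcal$. We have
$|j_e|\leq C/M$, and $j_e$ vanishes outside a part of $D$ of volume at
most $Cn^3b^3$. Hence $\|j_e\|^2\leq Cb$, and (a) holds with
$\Cp=\Lambda/(Cb)$.

For the link $e$ from $0$ to $(0,0,N)$ let
$F(x):=\zeta(x/b)(-x_2,x_1,0)$. Here $\zeta$ is a smooth cut-off function
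supported in the column, equal to one on $[-2n,2n]^2\times[8n,12n]$, with
$|\nabla\zeta|\leq C/n$. Then $|\nabla F|\leq C$ and
$\|\curl F\|^2\leq Cn^3b^3$. Replacing $\gamma_{s,i}$ by the polygon
through $x_{z,i},bz,bz',x_{z',i}$ changes the line integral of $F_\rho$
by at most $Cb^2$. The outer pieces of these polygons cancel between
consecutive steps, and $F_\rho$ vanishes near the nodes. Since also
$|F_\rho-F|\leq C$, it follows from \eqref{eq:area} that
\begin{equation*}
  \int j_e\cdot F\,dx\geq n^4b^2-Cn^3b^2\geq n^4b^2/2 .
\end{equation*}
We let $F_e$ be $F$ divided by this integral, and we treat all other
links in the same way. The supports are disjoint and do not meet the
currents of other links. Thus (b) holds with $\Ind=n^5b/C$.

Lemma~\ref{lmm:high} below gives (c) with $T^2=C(\Lambda+n^9)\log n$. For
$n=\lfloor\Lambda^{1/9}\rfloor$ we obtain a complete band gap with
\begin{equation*}
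  \Bigl(\frac{\omega_+}{\omega_-}\Bigr)^2=\frac{\Ind\Cp}{T^2}
  \geq\frac{\Lambda n^5}{C(\Lambda+n^9)\log n}
  \geq\frac{\Lambda^{5/9}}{C\log\Lambda}.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{lmm:high}
Let $j_e$ be given by \eqref{eq:cable}. If $A\in H^1(\R^3)^3$ and
$\int A\cdot j_v\,dx=0$ for all $v\in\Zcal$, then
$[A]^2\leq C(\Lambda+n^9)\log n\,\|\nabla A\|^2$.
\end{lemma}

\begin{proof}
The last two terms in $V_i(s)$ telescope, so the sum of $V$ over every
cycle of the coarse graph vanishes. Hence there is a function $U$ on the
sites with $U(z')-U(z)=V(s)$ for all steps. We turn $U$ into a potential
on $\R^3$ in three stages, using the partition of unity $\varphi$ from
Lemma~\ref{lmm:interp}.

\emph{Extension to the coarse lattice.} We extend $U$ to $\Z^3$ so that
the defects $d(z,z'):=U(z')-U(z)-ba_z\cdot(z'-z)$ satisfy
\begin{equation}\label{eq:coarse}
  \sum_{|z-z'|=1}d(z,z')^2\leq Cn^6b\|\nabla A\|^2 .
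\end{equation}
For a node $q$ let $\bar a_q:=A_{Nb}(bq)$, and put
\begin{equation*}
  U_0(z):=\sum_q\varphi\Bigl(\frac{z-q}N\Bigr)
  \bigl(U(q)+b\bar a_q\cdot(z-q)\bigr).
\end{equation*}
Let $W:=U-U_0$ on the sites. At the other lattice points of the column
$[-3n,3n]^2\times[5n,15n]$ we set $W(z):=\chi(z_1,z_2)W(0,0,z_3)$. Here
$\chi=1$ on $[-2n,2n]^2$, $\chi=0$ outside $(-3n,3n)^2$, and
$|\nabla\chi|\leq C/n$. We proceed likewise in all columns, set $W:=0$ at
the remaining points, and define $U:=U_0+W$ on $\Z^3$.

Fix a node $q$, consider only points within distance $3N$ of $q$, and
write
\begin{equation*}
  \kappa:=n^{3/2}b^{1/2}\|\nabla A\|_{L^2(B(bq,10Nb))},\qquad
  \widetilde U(z):=U(z)-b\bar a_q\cdot z .
\end{equation*}
If $\Sigma$ is a set of such lattice points in one coordinate plane, then
$\sum_{z,z'\in\Sigma}(1+|z-z'|)^{-1}\leq Cn^3$. Lemma~\ref{lmm:trace}
with $r=b$ and the Cauchy--Schwarz inequality give
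\begin{equation}\label{eq:plane}
  \sum_{z\in\Sigma}\bigl(b|a_z-\bar a_q|+b^{1/2}g_z\bigr)\leq C\kappa .
\end{equation}
By \eqref{eq:mean}, $\widetilde U$ therefore varies by at most $C\kappa$
on any subpath of a link that lies in a coordinate plane. It varies by at
most $Cn\kappa$ on a whole link. Moreover
$Nb|\bar a_{q'}-\bar a_q|\leq C\kappa$ for nearby nodes $q'$, so
\begin{equation}\label{eq:U0}
  U_0(z)-b\bar a_q\cdot z
  =\sum_{q'}\varphi\Bigl(\frac{z-q'}N\Bigr)\widetilde U(q')+O(\kappa).
\end{equation}
The sum in \eqref{eq:U0} changes by $O(\kappa)$ between neighboring
lattice points. It is constant in the cube of half side $5n$ around a
node, and in a column it depends only on the height.

Consequently $W=O(\kappa)$ outside the columns and on their end faces.
Along a link, $W$ varies by $O(\kappa)$ at a fixed height and between
consecutive heights, and $W=O(n\kappa)$. The extension $W$ thus changes
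by $O(\kappa)$ between any two neighbors. With \eqref{eq:plane} and
\eqref{eq:U0} we get $|d(z,z')|\leq C\kappa$ whenever $q$ is a nearest
node to $z$. There are at most $Cn^3$ such points $z$, and summing over
$q$ proves \eqref{eq:coarse}.

\emph{Interpolation at the scale of the cable.} Let
\begin{equation*}
  \Phi(x):=\sum_{z\in\Z^3}\varphi(x/b-z)\bigl(U(z)+a_z\cdot(x-bz)\bigr),
  \qquad
  \delta(f):=\int_f(A_\rho-\nabla\Phi)\cdot dx ,
\end{equation*}
where $f$ runs through the unit edges of $\Z^3$.
Lemma~\ref{lmm:interp}, Poincar\'e's inequality and \eqref{eq:coarse}
give
\begin{equation}\label{eq:delta}
  \sum_f\delta(f)^2\leq Cb^2\sum_zg_z^2+Cb\sum_{|z-z'|=1}d(z,z')^2
  \leq Cn^9\|\nabla A\|^2 .
\end{equation}
For a step $s$ from $z$ to $z'$ let $\Gamma_{s,i}$ be the union of
$T_{z,i}$, $T_{z',i}$ and the bridge between them. On this set only $z$
and $z'$ contribute to $\Phi$. So Lemma~\ref{lmm:interp} and
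\eqref{eq:mean} show that $|\nabla\Phi-a_z|\leq Cb^{-1/2}g_z$ there, and
hence
\begin{equation}\label{eq:local}
  \sum_{i=1}^M\Bigl(\sum_{f\subset\Gamma_{s,i}}|\delta(f)|\Bigr)^2
  \leq Cb^3g_z^2 .
\end{equation}
In $S_z$ we have $\Phi(x)=U(z)+a_z\cdot(x-bz)$. The sum of $\delta$ along
$\gamma_{s,i}$ is therefore exactly $V_i(s)-V(s)$.

\emph{Correction on the strands.} Let
$\mu_{e,i}:=\sum_{s\in e}(V_i(s)-V(s))$. Let $\nu\geq n^3b/2$ be the
total number of unit edges in the bridges with one label on one link. We
define $w:\Z^3\to\R$ as follows. It vanishes off $\Ncal$ and at the
marked points in the boxes of the nodes. Its increment $dw(f)$ equals
$\delta(f)$ on the trees, and $\delta(f)-\mu_{e,i}/\nu$ on the bridges
labeled $i$ of the link $e$, oriented along $e$. These prescriptions are
consistent by the definition of $\mu_{e,i}$. From \eqref{eq:fluct} we get
\begin{equation}\label{eq:inside}
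  \sum_{f\subset\Ncal}\bigl(\delta(f)-dw(f)\bigr)^2
  =\frac1\nu\sum_{e,i}\mu_{e,i}^2\leq C\log n\,\|\nabla A\|^2 .
\end{equation}
On $\Gamma_{s,i}$, with $s\in e$, we have
\begin{equation*}
  |w|\leq\Bigl|\sum_{s'\in e\text{ before }s}
  \bigl(V_i(s')-V(s')\bigr)\Bigr|
  +|\mu_{e,i}|+\sum_{f\subset\Gamma_{s,i}}|\delta(f)| .
\end{equation*}
Each $\Gamma_{s,i}$ has at most $Cb$ vertices, and each link has at most
$Cn^3$ steps. So \eqref{eq:fluct} and \eqref{eq:local} imply
\begin{equation}\label{eq:w}
  \sum_{y\in\Z^3}w(y)^2\leq Cn^3b^4\log n\,\|\nabla A\|^2
  \leq Cn^9\log n\,\|\nabla A\|^2 .
\end{equation}

Finally we add the correctors on the cross-sections of the strands and
set
\begin{equation*}
  \phi(x):=\sum_{y\in\Z^3}\varphi(x-y)
  \bigl(\Phi(y)+w(y)+A_\rho(y)\cdot(x-y)\bigr).
\end{equation*}
For a unit edge $f$ from $y$ to $y'$, the affine functions belonging to
$y'$ and $y$ differ at $y'$ by
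$dw(f)-\delta(f)+\int_f(A_\rho-A_\rho(y))\cdot dx$. In the
$\rho$-neighborhood of $f$ only $y$ and $y'$ contribute to $\phi$.
Lemmas~\ref{lmm:trace} and \ref{lmm:interp} and Poincar\'e's inequality
therefore give
\begin{equation*}
  \|A-\nabla\phi\|_\eps^2\leq C\Lambda\|\nabla A\|^2
  +C\Lambda\sum_{f\subset\Ncal}\bigl(\delta(f)-dw(f)\bigr)^2
  +C\sum_f\bigl(\delta(f)-dw(f)\bigr)^2 .
\end{equation*}
The assertion follows from \eqref{eq:delta}, \eqref{eq:inside} and
\eqref{eq:w}.
\end{proof}

\begin{remark}
By the min-max principle, the Bloch frequencies of a periodic medium with
$1\leq\eps\leq\Lambda$ lie between $\Lambda^{-1/2}$ and $1$ times those
of the vacuum, which has no gap. Hence
$\omega_+/\omega_-\leq\Lambda^{1/2}$ for every complete gap of such a
medium. The optimal exponent thus lies in $[5/18,1/2]$.\hfill$\lozenge$
\end{remark}

\section*{Conclusions}
A thin tube of high permittivity is polarized almost only along its
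center curve. In a uniformly connected network this separates the
oscillations of the loops from all other modes, and a complete band gap
opens between them. The argument uses only local geometry. At high
contrast, three-dimensional gaps therefore need neither periodicity nor
hyperuniformity, although they do need bounded holes.

Coiling and stranding the tubes gives gaps that are wider than that of
the quarter-wave stack. The optimal growth exponent, and the smallest
contrast at which an isotropic disordered medium can have a complete gap,
remain open.

\appendix
\section*{Appendix}
\section{Routing the strands}\label{app:routing}
\begin{proof}[Proof of Lemma~\ref{lmm:routing}]
Let $m:=200p$, so that a box is a translate of $\{0,\dots,2m-1\}^3$. By a
\emph{line} we mean an axis parallel line of the grid
$\{0,\dots,m-1\}^3$. Indices are taken modulo $3$. We lift the line in
direction $k$ with transversal coordinates $(y_{k+1},y_{k+2})$ to the
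lattice line of the box with
$(x_{k+1},x_{k+2})=(2y_{k+1},2y_{k+2}+1)$. By parity, distinct lines have
disjoint lifts. If two lines cross, then a unit edge joins their lifts.

For a step between $z$ and the next site in the positive direction $k$,
we reserve in both boxes $M$ lines in direction $k$. Their transversal
coordinates lie in $\{0,\dots,p-1\}^2$ if $z_k$ is even, and in
$\{p,\dots,2p-1\}^2$ if $z_k$ is odd. The bridges join the lifts of
corresponding lines. In a box all reserved lines are distinct, each label
has at most six of them, and a coordinate plane contains at most $6p$.

We treat the labels one after another. For the label $i$ we choose a grid
point $y$, its \emph{hub}. We assign to $i$ its reserved lines, the three
lines through $y$, and one \emph{connector} for each reserved line. If
the reserved line has direction $k$ and transversal coordinates
$(c_{k+1},c_{k+2})$, the connector has direction $k+1$, $k$th coordinate
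$y_k$, and $(k+2)$th coordinate $c_{k+2}$. It meets the reserved line and
a line through $y$. We require that the lines through $y$ and the
connectors are neither reserved nor assigned to an earlier label, and
that no coordinate plane contains more than $p$ hubs.

Suppose that this has been achieved for the earlier labels. Then at most
$15p^2$ lines are occupied. A coordinate plane that contains a connector
also contains its hub or its reserved line. So each coordinate plane
contains at most $6p+6p+9p=21p$ occupied lines. In each direction at most
$p$ planes already contain $p$ hubs. A uniformly chosen $y$ therefore
violates the requirements with probability at most
$6\cdot21p/m+3\cdot15p^2/m^2+3p/m<1$, and a suitable hub exists.

The lifts of the at most $15$ lines assigned to $i$, together with the
unit edges at their crossings, form a connected graph. These graphs are
vertex disjoint, and we take spanning trees.
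\end{proof}

\section{Two auxiliary estimates}
\begin{lemma}\label{lmm:trace}
Let $B'\subseteq B$ be balls, let $A\in H^1(B)^3$, and let $a$ be the
mean of $A$ over $B'$. Let $\tau$ be a finite positive measure such that
$B(x,r)\subseteq B$ for all $x$ in its support. Then
\begin{equation*}
  \Bigl(\int|A_r-a|\,d\tau\Bigr)^2\leq C\|\nabla A\|_{L^2(B)}^2
  \iint\frac{d\tau(x)\,d\tau(x')}{|x-x'|+r},
\end{equation*}
where $C$ depends only on an upper bound for the ratio of the radii of
$B$ and $B'$.
\end{lemma}

\begin{proof}
By \cite[Lmm.~7.16]{GilTru},
$|A(x)-a|\leq C\int_B|x-y|^{-2}|\nabla A(y)|\,dy$ for a.e.\ $x\in B$.
Averaging gives the same bound for $|A_r(x)-a|$ with the kernel
$(|x-y|+r)^{-2}$. We integrate with respect to $\tau$, apply the
Cauchy--Schwarz inequality in $y$, and use that
\begin{equation*}
  \int_{\R^3}\frac{dy}{(|x-y|+r)^2(|x'-y|+r)^2}
  \leq C\min\Bigl\{\frac1r,\frac1{|x-x'|}\Bigr\}.\qedhere
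\end{equation*}
\end{proof}

\begin{lemma}\label{lmm:interp}
Let $\varphi(x)=\varphi_1(x_1)\varphi_1(x_2)\varphi_1(x_3)$, where
$\varphi_1\geq0$ is a fixed smooth function supported in $[-3/4,3/4]$
whose integer translates sum to one. In particular $\varphi_1=1$ on
$[-1/4,1/4]$. Given $h>0$ and affine functions $\ell_z$, $z\in\Z^3$, let
$I(x):=\sum_z\varphi(x/h-z)\ell_z(x)$. Call $z$ active at $x$ if
$|x/h-z|_\infty<3/4$. Then, for every active $z$,
\begin{equation*}
  |\nabla I(x)-\nabla\ell_z|\leq C\max\Bigl(
  |\nabla\ell_{z'}-\nabla\ell_{z''}|
  +h^{-1}|\ell_{z'}(hz')-\ell_{z''}(hz')|\Bigr).
\end{equation*}
The maximum is over neighboring active points $z',z''$, and it is zero if
there are none.
\end{lemma}

\begin{proof}
We differentiate
$I-\ell_z=\sum_{z'}\varphi(\cdot/h-z')(\ell_{z'}-\ell_z)$. Only active
points contribute at $x$. They form a product of sets of at most two
consecutive integers, so any two of them are joined by at most three unit
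edges between active points.
\end{proof}

\end{document}
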